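\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\dfemph}[1]{\textbf{#1}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Br}{\mathit{Br}}
\newcommand{\Fl}{\mathit{Fl}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ft}{\boldsymbol{\pi}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Uch}{Uch}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Affine Springer Fibers and Deligne--Lusztig Varieties]{Homogeneous Affine Springer Fibers and Deligne--Lusztig Varieties at $q=1$}
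\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cohomology of a homogeneous elliptic affine Springer fiber gives a bimodule over a rational Cherednik algebra and the braid group of a complex reflection group.
We prove the formula for this bimodule conjectured by Trinh--Xue, for all split almost simple groups and all elliptic slopes.
The bimodule is obtained by setting $q=1$ in the cohomology of a Deligne--Lusztig variety.
As consequences, we prove Trinh's character formula, determine the monodromy representations that occur, and express the characters of the finite-dimensional spherical modules through decomposition numbers of Brou\'e--Malle's Hecke algebras.
In type $E_8$, the labelling of unipotent characters in the formula must be allowed to depend on the slope.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}

Varagnolo--Vasserot~\cite{VV} and Oblomkov--Yun~\cite{OY} found finite-dimensional modules over Cherednik algebras in the cohomology of affine Springer fibers. In this paper we compute their characters.

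Let $G$ be an almost simple, simply-connected complex group of rank $r$, with Weyl group $W$ and reflection representation $\hh$. Let $\nu=d/m>0$ be in lowest terms, and put $\zeta=e^{2\pi i\nu}$. Assume that $m$ is a \dfemph{regular elliptic number}: some $w\in W$ fixes no nonzero vector and has a regular eigenvector with eigenvalue $\zeta$. The centralizer $C$ of $w$ acts on $\cc=\ker(w-\zeta)$ as a complex reflection group~\cite{Sp}, with braid group $\Br_C=\pi_1(\cc^\reg/C)$.

The space $\cc^\reg/C$ parametrizes the homogeneous affine Springer fibers of slope $\nu$. From their cohomology, Oblomkov--Yun construct a finite-dimensional, $\ZZ/2$-graded module $\mathcal{E}_\nu$ over the rational Cherednik algebra of $W$ with parameter $\nu$. It carries a commuting monodromy action of $\Br_C$. We write $[\mathcal{E}_\nu]$ for its even part minus its odd part, $\mathsf{O}_\nu$ for category O, and $\Delta_\nu(\chi)$, $L_\nu(\chi)$ for the standard and simple modules.

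\subsection{}\label{ss:label}

Trinh--Xue~\cite[Conj.\ 2]{TX} predicted $[\mathcal{E}_\nu]$ in terms of the finite groups $G(\FF_q)$. Let $T$ be a maximal torus of type $w$, and let $\Uch_T$ be the set of constituents of the Deligne--Lusztig character $R_T^G(1)$. This set does not depend on $q$, and the degree of $\rho\in\Uch_T$ is a polynomial $\Deg_\rho(q)$. Write $\rho_\chi$ for the principal series character indexed by $\chi\in\Irr(W)$.

By a \dfemph{labelling} we mean a bijection $\rho\mapsto\psi_\rho:\Uch_T\to\Irr(C)$ and signs $\varepsilon_\rho$ with the following properties. First,
\begin{equation}\label{eq:deg}
\Deg_\rho(\zeta)=\varepsilon_\rho\psi_\rho(1).
\end{equation}
Second, the map $\rho\mapsto\varepsilon_\rho\psi_\rho$ and its analogues for the $\Phi_m$-split Levi subgroups containing $T$ carry Lusztig induction to ordinary induction. Brou\'e--Malle--Michel showed that labellings exist~\cite{BMM}. They are not unique.

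Brou\'e--Malle~\cite{BMa} define a quotient $H(x)$ of the group algebra of $\Br_C$, depending on a variable $x$ and deforming $\CC C$. We identify $\Irr(C)$ with the set of irreducible characters of $H(x)$, and write $\psi|_{x=1}$ for the specialization of $\psi$ to the algebra $H(1)$, which is not semisimple. If $\rho_\chi\in\Uch_T$, we abbreviate $\psi_{\rho_\chi},\varepsilon_{\rho_\chi}$ to $\psi_\chi,\varepsilon_\chi$. Otherwise we put $\psi_\chi=0$ and $\varepsilon_\chi=0$.

\begin{mainthm}\label{main}
For every $G$ and $\nu$ as above:
\begin{enumerate}
\item The action of $\Br_C$ on $\mathcal{E}_\nu$ is semisimple and factors through $H(1)$.
\item There is a labelling such that, in $\mathsf{K}_0(\mathsf{O}_\nu)\otimes\mathsf{K}_0(H(1))$,
\[
[\mathcal{E}_\nu]=\sum_{\chi\in\Irr(W)}\varepsilon_\chi\,[\Delta_\nu(\chi)]\otimes[\psi_\chi|_{x=1}].
\]
For infinitely many $q$, it is the labelling defined by the cohomology of the Deligne--Lusztig variety of slope $\nu$, as in Theorem~\ref{thm:dl}.
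\end{enumerate}
\end{mainthm}

Taking Euler-graded characters gives the split case of~\cite[Conj.\ 2]{TX}. For $\nu\le\frac12$, the variety in (2) is an ordinary Deligne--Lusztig variety for $T$, so the labelling is of the kind proposed in~\cite[\S5]{TX}. The conjecture does not mention that the labelling can depend on $d$. We show in \S\ref{ss:e8} that in type $E_8$ it must.

Write $\mathcal{E}_\nu=\bigoplus_D L_D\otimes D$, where $D$ runs over the simple $H(1)$-modules.

\begin{maincor}\label{cor}
\begin{enumerate}
\item We have $[L_D]=\pm\sum_\chi\varepsilon_\chi\,[\psi_\chi|_{x=1}:D]\,[\Delta_\nu(\chi)]$. Hence $D$ occurs in the monodromy if and only if it is a composition factor of some $\psi_\chi|_{x=1}$.
\item The simple spherical module satisfies
\[
[L_\nu(1)]=\sum_\chi\varepsilon_\chi\,[\psi_\chi|_{x=1}:\mathrm{triv}]\,[\Delta_\nu(\chi)].
\]
\item In $\mathsf{K}_0(\mathsf{O}_\nu)$, we have $[\mathcal{E}_\nu]=\sum_\chi\Deg_{\rho_\chi}(\zeta)\,[\Delta_\nu(\chi)]$.
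\end{enumerate}
\end{maincor}

Part (3) was conjectured by Trinh~\cite{Tr}. Part (2) equates \emph{inverse} decomposition numbers for $W$ with decomposition numbers for $C$, up to sign. This is the numerical pattern of the level-rank duality proposed in~\cite{TX}.

\subsection{}

The proof has three steps. In Section~\ref{sec:hecke}, we show that $H(q)$ is the endomorphism algebra of the cohomology of a variety $X(\beta,F)$, whose points are galleries of Borel subgroups that are periodic up to the Frobenius map $F$. In Section~\ref{sec:asf}, we use Stokes data to replace the affine Springer fiber by a space of galleries that are periodic up to a unipotent element. In Section~\ref{sec:proof}, we show that the second space behaves like $X(\beta,F^n)$ at $n=0$. To do so, we count galleries with two periods and exchange the roles of the periods. The count then becomes a linear recurrent sequence in $n$, and a Lefschetz formula that remains valid at $n=0$ identifies its initial term.

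\subsection{}

Trinh--Xue checked their conjecture at Coxeter slopes and against the examples of relative rank at most $2$ in~\cite{OY}. Their other conjecture, on blocks, is studied by Chlouveraki--Malle~\cite{CM}. For $\mathrm{GL}_n$ at non-elliptic slopes, see~\cite{BHM}. Hecke relations for the monodromy arise from nearby cycles in~\cite{GVX,VX,LTVX,X}, which offer another route to Theorem~\ref{main}(1). That method works at $x=1$, whereas the formula in (2) involves the deformation $H(x)$.

The comparison of affine Springer fibers with varieties of galleries was proposed by Trinh~\cite{Tr}, who counted the points of the latter, and by Bezrukavnikov--Boixeda Alvarez--McBreen--Yun~\cite{BBMY}, on whose results Section~\ref{sec:asf} relies. Braid actions on Stokes data are studied by Boalch~\cite{Bo}. The exchange of two periods extends the argument behind Shintani descent for Deligne--Lusztig varieties~\cite{DM85}.

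Theorem~\ref{thm:dl} belongs to the conjectures of Brou\'e--Malle and Brou\'e--Michel~\cite{BMa,BMi}. The reduction to Levi subgroups in its proof comes from~\cite{DM06,DMR}. Eteve~\cite{Et} recently proved that the cohomology groups are disjoint for suitable roots of the full twist and, in the split case, that the braid group generates the endomorphism algebra. We need all slopes, twisted groups, and the Hecke relations, so we give a full proof.

\subsection{Open Questions}

We do not treat the non-split case of~\cite[Conj.\ 2]{TX}, whose statement assumes~\cite[Conj.\ 8.2.5]{OY}. Nor do we lift Corollary~\ref{cor} to an equivalence of categories.

\section{Braids and Galleries}\label{sec:braid}

\subsection{}

In Sections~\ref{sec:braid}--\ref{sec:hecke}, $G$ is any connected reductive group, with flag variety $\mathcal{B}$ and root system $\Phi$. The space $\hh$ is its complexified cocharacter lattice, and $\phi$ is a finite-order automorphism of its based root datum. Traces on cohomology are alternating sums. In positive characteristic we use \'etale cohomology and identify the coefficient field with $\CC$.

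Let $\Br_W^+\subseteq\Br_W$ be the positive braid monoid, $l$ the length homomorphism, $\mathbf{w}$ the reduced lift of $w\in W$, and $\ft=\mathbf{w}_0^2$ the full twist. Write $u\preceq u'$ if $u^{-1}u'\in\Br_W^+$.

The group $\Br_W\rtimes\langle\phi\rangle$ acts on the universal cover $\mathcal{Y}$ of $\hh^\reg$. The locus in $\mathcal{Y}$ where the real part is regular is a disjoint union of \dfemph{chambers} $u\mathcal{Y}_1$ for $u\in\Br_W$, where the real part is dominant on $\mathcal{Y}_1$. Multiplication by $e^{i\theta}$ lifts to a flow $R_\theta$, with $R_{2\pi}=\ft$. A flow line leaving $u\mathcal{Y}_1$ enters $u\mathbf{w}_J\mathcal{Y}_1$, where $J$ is the set of walls being crossed and $w_J$ is the longest element of $W_J$. Thus a flow line visits an increasing chain in $\Br_W$. An arc of angle at most $\pi$ crosses each wall at most once, so it gives a reduced braid.

\subsection{}\label{ss:beta}

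Let $\nu>0$ have denominator $m$, and suppose that $w\phi$ has an eigenvector $a\in\hh^\reg$ with eigenvalue $\zeta=e^{2\pi i\nu}$. Put $\cc=\ker(w\phi-\zeta)$ and $C=Z_W(w\phi)$. Then $\cc^\reg=\cc\cap\hh^\reg$ is the complement of the reflecting hyperplanes of $C$; see~\cite{Sp,BMi}.

After rotating and conjugating, we may assume that $a\in\mathcal{Y}_1$. The \dfemph{braid of slope $\nu$} is the lift $\beta\in\Br_W^+$ of $w$ such that $R_{2\pi\nu}a=\beta\phi a$. It has length $\nu|\Phi|$, and $(\beta\phi)^j=\ft^{j\nu}$ when $j$ is sufficiently divisible. The inclusion of $\cc^\reg$ induces a homomorphism $\Br_C\to\Br_W$, whose image contains $\ft$ and centralizes $\beta\phi$. We omit this homomorphism from the notation.

\subsection{}

A \dfemph{gallery} is a map $\xi:\Br_W\to\mathcal{B}$ such that $\xi(u)$ and $\xi(u\mathbf{s})$ are in relative position $s$, for all $u$ and all simple reflections $s$. By Deligne~\cite{D97}, a map with this property on an interval $[u,u']$ is the same as one on any maximal chain from $u$ to $u'$, and its values are regular functions of the values on that chain. Hence a gallery is freely determined by its restriction to a two-sided chain whose intervals exhaust $\Br_W$, such as the chain of a flow line. For $b\in\Br_W$, put
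\[
(D_b\xi)(u)=\xi(bu).
\]

Now let $F$ be a $q$-Frobenius map on $G$ inducing $\phi$, and put $(F\xi)(u)=F(\xi(\phi^{-1}u))$. Call $\beta\in\Br_W^+$ \dfemph{cofinal} if $\ft\preceq\beta\phi(\beta)\cdots\phi^{j}(\beta)$ for some $j$. For such $\beta$, restriction to $[1,\beta]$ identifies
\[
X(\beta,F)=\{\xi\mid D_\beta\xi=F\xi\}
\]
with the Deligne--Lusztig variety of~\cite{BMi}. If $\beta=\mathbf{s}_1\cdots\mathbf{s}_k$, this is the variety of sequences $(B_0,\dots,B_k=FB_0)$ with $B_{i-1},B_i$ in position $s_i$. It is smooth of dimension $k$. Allowing $B_{i-1}=B_i$ gives a smooth compactification with normal crossing boundary.

We use the following facts~\cite{DL,Lu,DMR}. All $G^F$-constituents of $\HH_c^*(X(\beta,F))$ are unipotent. The alternating sum is $R_T^G(1)$, where the type of $T$ is the image of $\beta\phi$. If $\phi^j=1$, then the eigenvalues of $F^j$ are roots of unity times powers of $q^{1/2}$.

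If $b$ and $\beta'=b^{-1}\beta\phi(b)$ are positive, and $\beta,\beta'$ are cofinal, then $D_b:X(\beta,F)\to X(\beta',F)$ is a morphism. A power of $F$ factors through it, so it is finite and induces an isomorphism on cohomology. Taking $\beta$ of slope $\nu$, we get an action $b\mapsto D_b^*$ of $\Br_C$ on $\HH_c^*(X(\beta,F))$ that commutes with $G^F$. By the same remark, this bimodule does not depend on the basepoint $a$.

\section{A Lefschetz Formula}

\subsection{}

Let $X$ be a variety over $\bar\FF_q$, with a compactification $\bar X$ whose boundary is an effective Cartier divisor $\partial$. The \dfemph{height} $h(\xi)$ of a point $\xi\in X(\bar\FF_q(\!(\tau)\!))$ is the order of contact of the corresponding arc with $\partial$. If $f:X\to X'$ is proper and $h'$ is a height on $X'$, then $\kappa^{-1}h\le h'\circ f\le\kappa h$ for some constant $\kappa$. Indeed, the two boundaries have the same support on the closure of the graph.

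\begin{lem}\label{lem:lef}
Let $X$ be smooth and $f:X\to X$ finite. Suppose that $d(f^j)=0$ and $h\circ f^j\ge\Lambda h$ for some $j\ge1$ and $\Lambda>1$. Then $\tr(f^*\mid\HH_c^*(X))=|X^f|$.
\end{lem}

\begin{proof}
Choose integers $a_0>a_1>\dots>a_{j-1}>a_0/\Lambda>0$. Let $\bar X'$ be the closure of the image of $(1,f,\dots,f^{j-1}):X\to\bar X^j$, with boundary $\partial'=\sum_i a_i\,\mathrm{pr}_i^*\partial$. Its height $h'=\sum_i a_i\,h\circ f^i$ satisfies $h'\circ f\ge\Lambda'h'$ for some $\Lambda'>1$.

Normalize the closure of the graph of $f$ in $\bar X'\times\bar X'$, and let $c_1,c_2$ be the projections extending $f$ and the identity. Testing on arcs transverse to the boundary components gives $c_1^*\partial'\ge\Lambda'c_2^*\partial'$. So the ideal $I$ of $\partial'$ satisfies $c_1^*I\subseteq c_2^*I$ and $c_1^*I^N\subseteq c_2^*I^{N+1}$ for large $N$. That is, the correspondence is contracting near $\partial'$ in the sense of Varshavsky. By~\cite[Thm.\ 2.1.3]{Va}, a component of its fixed locus that meets $\partial'$ lies over $\partial'$, and its local term can be computed after restricting the sheaf to $\partial'$. For the extension by zero of the constant sheaf on $X$, these terms vanish. At a fixed point in $X$, the differential of $f$ is nilpotent. So the point is transversal and contributes $1$.
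\end{proof}

The lemma applies if some power of $f$ is a power of $F$. It also applies to $F^kf'$ for a fixed finite $f'$ and large $k$. We need a uniform version.

\begin{prop}\label{prop:lef}
Let $\phi=1$, and let $\beta,b\in\Br_W^+$ be commuting cofinal braids. There exists $n_0$ such that for all $n\ge n_0$, all $k\ge0$, and all $g\in G^{F^n}$, the trace of $(gF^kD_b)^*$ on $\HH_c^*(X(\beta,F^n))$ is the number of fixed points of $gF^kD_b$.
\end{prop}

\begin{proof}
Choose $j$ such that $b'=\beta^{-1}b^j$ is positive, and fix words for $\beta$ and $b'$. Let $h_\beta(\xi)$ be the sum of the orders of contact of consecutive Borels along the word for $\beta$, and define $h_{b'}$ likewise. Then $h_\beta$ is a height on $X(\beta,F^n)$.

The words $b'\beta$ and $\beta b'$ give two compactifications of the variety of galleries on the interval $[1,b'\beta]$. So there is a constant $\kappa$, independent of $n$, such that
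\[
h_{b'}(\xi)+h_\beta(D_{b'}\xi)\ge\kappa^{-1}\bigl(h_\beta(\xi)+h_{b'}(D_\beta\xi)\bigr).
\]
On $X(\beta,F^n)$, we have $h_{b'}(D_\beta\xi)=q^nh_{b'}(\xi)$. If $q^n>\kappa$, we deduce that $h_\beta\circ D_{b'}\ge\kappa^{-1}h_\beta$. Finally, $(gF^kD_b)^j=g'F^{jk+n}D_{b'}$ for some $g'\in G^{F^n}$. So Lemma~\ref{lem:lef} applies with $\Lambda=q^n/\kappa$.
\end{proof}

\section{Cyclotomic Hecke Algebras}\label{sec:hecke}

\subsection{}\label{ss:bm}

Keep the setup of \S\ref{ss:beta}. Let $T$ have type $w\phi$, and put $X=X(\beta,F)$. Throughout, $q$ is an even power of a prime $p>5$.

We recall the definition of $H(x)$. Say that $G$ has \dfemph{$\zeta$-rank one} if $\cc\cap\hh^W$ is a hyperplane in $\cc$. Then $C$ is cyclic, of some order $e$, and $\Br_C$ is generated by the rotation $\sigma$ through the angle $2\pi/e$. Brou\'e--Malle attach to each of the $e$ characters $\rho\in\Uch_T$ a monomial $v_\rho(x)$, with these properties:
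\begin{enumerate}
\item[(a)] The trivial character has $v_1=1$, and $\sum_\rho\langle\rho,R_T^G(1)\rangle\Deg_\rho(x)\,v_\rho^{-j}=0$ for $0<j<e$.
\item[(b)] The polynomial $\prod_\rho(\sigma-v_\rho)$ lies in $\ZZ[x,\sigma]$ and is congruent to $\sigma^e-1$ modulo $\Phi_m(x)$.
\item[(c)] Let the character field of $\rho$ be $\QQ(e^{2\pi i/n})$ with $n\in\{1,3,4,5\}$. The Galois conjugates of $\rho$ receive the monomials $\pm\eta x^c$, where the sign and $c\in\frac12\ZZ$ are fixed and $\eta$ runs over the primitive $n$th roots of unity.
\end{enumerate}
Property (a) restates the formula for unipotent degrees in terms of Schur elements. Since $q$ is a square, no other fields occur in (c)~\cite[Cor.\ 4.5.6]{GM}. Properties (b) and (c) can be read from the lists of parameters in~\cite{BMa}; see also~\cite[\S8]{TX}. In classical types, $n=1$.

In general, the centralizer of each reflecting hyperplane of $C$ is a Levi subgroup of $\zeta$-rank one. The algebra $H(x)$ is defined by imposing, on each braid reflection, the relation $\prod_\rho(\sigma-v_\rho)=0$ of the corresponding Levi. It is free of rank $|C|$~\cite{Ts}. It is split semisimple over $\CC(x^{1/N})$ for some $N$~\cite{Ma}, and its character values are Laurent polynomials in $x^{1/N}$. We specialize $x$ to positive numbers using positive roots. Another choice of roots would only alter the labelling.

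Let $\Br_C$ act on $\HH_c^*(X)$ from the right by $b_*=q^{l(b)}(D_b^*)^{-1}$, and put
\[
M_\rho=\mathrm{Hom}_{G^F}\Bigl(\rho,\bigoplus\nolimits_i\HH_c^i(X)\Bigr).
\]

\begin{thm}\label{thm:dl}
Let $q$ be a sufficiently large even power of $p$. Then the action $b\mapsto b_*$ factors through $H(q)$, which is semisimple. There is a labelling such that $M_\rho$ is irreducible with character $\psi_\rho|_{x=q}$, and $\rho$ occurs in $\HH_c^i(X)$ only if $(-1)^i=\varepsilon_\rho$.
\end{thm}

\subsection{Absence of Cancellation}

\begin{prop}\label{prop:parity}
We have $\sum_\rho(\dim M_\rho)^2=|C|$, and each $\rho$ occurs in degrees of only one parity.
\end{prop}

\begin{proof}
Since $\sum_\rho\langle\rho,R_T^G(1)\rangle^2=|C|$, it suffices to show that $\sum_\rho(\dim M_\rho)^2\le|C|$. Choose a word $\mathbf{s}_1\cdots\mathbf{s}_k$ for $\beta$ that refines the chain of the flow line through $a$, and let $j:X\to\bar X$ be the resulting compactification. By Poincar\'e duality, our sum is the total dimension of
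\[
\HH_c^*(X\times\bar X,\ \CC\boxtimes Rj_*\CC)^{G^F}.
\]

Write a point of $X\times\bar X$ as $((B_i),(B_i'))$. Start from the pair $p_0=(B_0,B_0')$. For each factor $\mathbf{w}_J$ of $\beta$, advance the first entry through the letters of $\mathbf{w}_J$, and then the second entry. This gives pairs $p_0,\dots,p_{2k}=Fp_0$. Stratify $X\times\bar X$ by their relative positions $y_0,\dots,y_{2k}=\phi(y_0)$. A step with letter $s$ either changes $y$ to $sy$ (first entry) or $ys$ (second entry), or leaves $y$ unchanged. In the last case, call it a \dfemph{fold}. A fold in the first entry requires $sy<y$, because $B_{i-1}\ne B_i$.

\emph{Step 1. A stratum contributes zero if it has a fold in the second entry with $ys<y$.}
Let $\mathcal{O}_i$ be the stack of pairs in position $y_i$ modulo $G$, and $\mathcal{Z}_i$ the stack of possible $(p_{i-1},p_i)$ modulo $G$. By Lang's theorem, the stratum modulo $G^F$ is
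\begin{equation}\label{eq:stack}
\{(p_0,\dots,p_{2k},g)\mid p_{2k}=gFp_0\}/G.
\end{equation}
This is a base change of the product of the maps $\mathcal{Z}_i\to\mathcal{O}_{i-1}\times\mathcal{O}_i$. The boundary of $\bar X$ has normal crossings, so the coefficient complex is a tensor product of complexes pulled back from the $\mathcal{Z}_i$. By the K\"unneth formula, it is enough that the fiber of one of these maps have no compactly-supported cohomology.

That fiber is a torsor, under a connected group, over the variety of choices for $p_i$ given $p_{i-1}$. For the fold in question, this variety is $\mathbf{A}^1$, and the coefficient is the derived direct image of the constant sheaf on $\mathbf{A}^1-\{0\}$. Its compactly-supported cohomology is zero.

\emph{Step 2. The remaining strata have no folds.}
Let $a(\theta)$ be the $W$-conjugate of $e^{i\theta}a$ with dominant real part, and let $a'(\theta)=a(\theta-\delta)$ for small $\delta>0$. As $\theta$ runs from $0$ to $2\pi\nu$, these two vectors are reflected by simple reflections, in the order of our $2k$ steps. When one of them is reflected by $s=s_\alpha$, the value of $\alpha$ on it is $ic$ with $c>0$, and the other has strictly dominant real part. Fix an invariant Hermitian form on $\hh$, linear in its first argument, and follow the number
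\[
\im\,(a(\theta),\,y\,a'(\theta)),
\]
where $y$ is the current relative position. It is unchanged by rotation and by steps that are not folds. A fold in the first entry adds $-c\,(y^{-1}\alpha^\vee,\re a'(\theta))$, which is positive since $sy<y$. A fold in the second entry adds $c\,(\re a(\theta),y\alpha^\vee)$, which is positive since $ys>y$. But the number returns to its initial value, because $a(\theta+2\pi\nu)=\phi a(\theta)$. So there are no folds.

\emph{Step 3.}
A stratum without folds is determined by $y_0$, and $w^{-1}y_0w=\phi(y_0)$ means that $y_0\in C$. It lies in $X\times X$, so the coefficients are constant. We show that it contributes dimension $1$. The stack \eqref{eq:stack} is smooth, so we may compute its ordinary cohomology.

Fix $p_0$, with stabilizer $K$, and a maximal torus $T_0\subseteq K$. The sequences $(p_i)$ form an iterated affine-line bundle, which has a $T_0$-fixed point. The choices of $g$ form an $F(K)$-torsor over it. So we need the $T_0$-equivariant cohomology of the fiber $g_0F(K)$ over the fixed point, where we can choose $g_0$ to conjugate $F(T_0)$ to $T_0$. This fiber has the same cohomology as $g_0F(T_0)$. By Lang's theorem, $T_0$ acts transitively on the latter, with finite stabilizer.
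\end{proof}

From now on, $\varepsilon_\rho$ is the sign such that $\langle\rho,R_T^G(1)\rangle=\varepsilon_\rho\dim M_\rho$.

\subsection{The Cyclic Case}

\begin{prop}\label{prop:cyclic}
If $G$ has $\zeta$-rank one, then $\prod_\rho(\sigma_*-v_\rho(q))=0$ on $\HH_c^*(X)$.
\end{prop}

\begin{proof}
Since $\sigma^e=\ft$, some power of $D_\sigma$ is a power of $F$. So Lemma~\ref{lem:lef} applies to $gD_\sigma^j$ for all $g\in G^F$ and $j>0$.

Let $0<j<e$. The braid $\sigma^j$ comes from an arc of angle less than $2\pi$, so it is a product $\mathbf{w}_1\mathbf{w}_2$ of two reduced braids. If $\xi(\sigma^j)=\xi(1)$, then $w_1w_2=1$, which is false. So $D_\sigma^j$ has no fixed points, and its trace is zero. The Euler characteristic of $X$ is nonzero, so a Vandermonde determinant shows that $\sigma_*$ has at least $e$ distinct eigenvalues. By Proposition~\ref{prop:parity}, the spaces $M_\rho$ for $\rho\in\Uch_T$ are therefore lines, on which $\sigma_*$ acts by distinct scalars $\lambda_\rho$. Writing $c_\rho=\varepsilon_\rho\rho(1)$ and $v_\rho=v_\rho(q)$, we have
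\begin{equation}\label{eq:moments}
\sum_\rho c_\rho\lambda_\rho^{-j}=0=\sum_\rho c_\rho v_\rho^{-j}\qquad(0<j<e).
\end{equation}
The trivial character occurs in top degree. There, $D_\sigma^*$ acts on the invariants by a positive number, and comparison with $F$ shows that this number is $q^{l(\sigma)}$. So $\lambda_1=1$. It remains to prove that $\{\lambda_\rho\}=\{v_\rho\}$.

The class function $\sum_\rho\varepsilon_\rho\lambda_\rho^{-1}\rho$ takes rational values, by Lemma~\ref{lem:lef}. So the injective map $\rho\mapsto\lambda_\rho$ is Galois-equivariant, and $\lambda_\rho$ generates the character field $\QQ(e^{2\pi i/n})$ of $\rho$. It is also a root of unity times a rational power of $p$. As $p$ is unramified in this field, $\lambda_\rho=\pm\eta p^{r_\rho}$ with $r_\rho\in\ZZ$ and $\eta$ a primitive $n$th root of unity.

By Lagrange interpolation, \eqref{eq:moments} gives
\[
c_\rho\Big/\sum\nolimits_{\rho'}c_{\rho'}=\prod_{\rho'\ne\rho}(1-\lambda_{\rho'}/\lambda_\rho)^{-1}.
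\]
The right side has $p$-adic valuation $\sum_{\rho'}\max(0,r_\rho-r_{\rho'})$. These valuations determine the ordering of the $r_\rho$, and then their successive differences. Since $r_1=0$, they determine the $r_\rho$. The same reasoning applies to the $v_\rho$. So by (c), we can permute the $v_\rho$ within Galois orbits, on which $c_\rho$ is constant, to arrange that $\lambda_\rho=\pm v_\rho$ for all $\rho$.

Divide $\Uch_T$ into sets $\Sigma_+$ and $\Sigma_-$ according to this sign. By \eqref{eq:moments}, the sum of $c_\rho v_\rho^{-j}$ over either set vanishes for the $\lfloor e/2\rfloor$ odd values of $j$. One of the two sets has at most $\lfloor e/2\rfloor$ elements. A Vandermonde determinant in the $v_\rho^{-2}$ shows that its parameters are stable under negation. This set cannot be $\Sigma_+$. Indeed, $\Sigma_+$ contains the trivial character, which is the only unipotent character of degree prime to $p$, and hence the only one with $r_\rho=0$. So the parameters of $\Sigma_-$ are stable under negation, and $\{\lambda_\rho\}=\{v_\rho\}$.
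\end{proof}

\subsection{Levi Subgroups}

The $\Phi_m$-split Levis containing $T$ correspond to the centralizers of points $a_0\in\cc$. Given $a_0$, choose the basepoint in the form $a=a_0+a_1$ with $a_1$ small. After rotating and conjugating, we may assume that $\re a_0$ is dominant, and that $a_0$ and $\re a_0$ have the same stabilizer $W_I$.

Rotating $a_1$ first and $a_0$ second gives a factorization
\[
\beta=\beta_L\,\mathbf{u}_1\cdots\mathbf{u}_k,\qquad\beta_L\in\Br_{W_I}^+.
\]
Here $u_i$ carries a set of simple roots $I_i$ onto $I_{i-1}$, with $I_0=I$ and $I_k=\phi(I)$. Let $L$ be the standard Levi of type $I$, with Frobenius map $F'=\dot uF$, where $\dot u=\dot u_1\cdots\dot u_k$. Then $\beta_L$ is the braid of slope $\nu$ for $(L,F')$. Let $X_L=X(\beta_L,F')$ and $C_L=C\cap W_I$. Let $U_i$ be the unipotent radical of the standard parabolic $P_{I_i}$. The group $G^F\times L^{F'}$ acts on
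\[
\tilde X=\{(g_iU_i)_{0\le i\le k}\mid g_{i-1}^{-1}g_i\in U_{i-1}\dot u_iU_i,\ g_kU_k=F(g_0U_0)\}.
\]

\begin{lem}\label{lem:levi}
\begin{enumerate}
\item $\HH_c^*(X)\simeq\HH_c^*(\tilde X)\otimes_{L^{F'}}\HH_c^*(X_L)$, with $\Br_{C_L}$ acting on the second factor.
\item For large $q$, the virtual bimodule $\HH_c^*(\tilde X)$ induces $R_L^G$ on unipotent characters.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This comes from the transitivity isomorphism $\tilde X\times^{L^{F'}}X_L\simeq X$; see~\cite[\S\S2.3, 5.2]{DMR}. Explicitly, $g_iU_i$ identifies $L$ with the reductive quotient of $g_iP_{I_i}g_i^{-1}$. A point $((g_iU_i),\xi)$ goes to the gallery whose value at $b\mathbf{u}_1\cdots\mathbf{u}_i$, for $b\in\Br_{W_I}$, is the preimage of $\xi(b)$ in this parabolic. This construction commutes with $D_b$ for $b\in\Br_{C_L}$.

(2) Call $h\in L^{F'}$ generic if the connected centralizer of its semisimple part $h_s$ lies in $L$. Suppose that $h$ is generic and that a point of $\tilde X$ is fixed by the semisimple part of $(g,h)$. Then $g_0U_0$ has a unique representative $g_0$ with $g_0^{-1}g_sg_0=h_s$. Each later coset is the unique fixed point in an affine space, so $g_iU_i=g_0\dot u_1\cdots\dot u_iU_i$. Thus the fixed locus is finite. By~\cite[Thm.\ 3.2]{DL}, the trace of $(g,h)$ is
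\[
|\{g_0\in G\mid g_0^{-1}F(g_0)=\dot u,\ g_0^{-1}gg_0=h\}|.
\]
This depends only on $\dot u$. So it agrees with the trace on the variety defining $R_L^G$, which is the case $k=1$.

The two restriction maps therefore agree at generic elements. Both send unipotent characters to combinations of unipotent characters, by transitivity and the disjointness of series for these varieties~\cite{BR}. Such combinations are invariant under the center of $L^{F'}$. For large $q$, every coset of the center contains a generic element.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dl}}

By Proposition~\ref{prop:cyclic} and Lemma~\ref{lem:levi}(1), the action factors through $H(q)$.

By Zsigmondy's theorem, $\Phi_m(q)$ has a prime divisor $\ell$ that tends to infinity with $q$. Assume that $\ell>|W|$, and fix a prime of $\bar\QQ$ above it. By (b), the reduction of $H(q)$ is the semisimple algebra $\bar\FF_\ell C$. So $H(q)$ is semisimple, and specialization identifies the irreducible characters of $H(x)$, $H(q)$, and $\bar\FF_\ell C$.

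The $\ell$-torsion of $T^F$ is a reduction of the eigenspace $\cc$. For large $\ell$, it therefore contains a regular element $t$. By~\cite[Cor.\ 7.6]{DL},
\begin{equation}\label{eq:cong}
\varepsilon_\rho\dim M_\rho=\rho(t)\equiv\rho(1)\pmod\ell.
\end{equation}
A gallery fixed by $t$ consists of Borels containing $T$, so it is determined by $\xi(1)$. Hence $X^t$ is a $C$-torsor, on which $D_b$ acts through the image $\bar b\in C$.

Suppose that $\bar b\ne1$. After multiplying $b$ by a suitable power of $\ft$, we can apply Lemma~\ref{lem:lef} to $D_b$. The group $\langle t\rangle$ acts freely on the fixed points of $D_b$, so the trace of $D_b^*$ is divisible by $\ell$. Together with \eqref{eq:cong} and Proposition~\ref{prop:parity}, this shows that the character of $\sum_\rho(\dim M_\rho)M_\rho$ reduces to the regular character of $C$. That is,
\[
\sum_\rho\dim M_\rho\cdot[M_\rho:\psi]\equiv\psi(1)\pmod\ell\qquad\text{for all }\psi\in\Irr(C).
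\]
Both sides lie between $0$ and $|C|$, so they are equal. But $[M_\rho:\psi]>0$ implies that $\dim M_\rho\ge\psi(1)$. So each $\psi$ occurs in exactly one $M_\rho$, and is equal to it. This defines the bijection $\rho\mapsto\psi_\rho$.

Since $\Deg_\rho(\zeta)$ is an integer~\cite{BMM}, \eqref{eq:cong} gives \eqref{eq:deg} for large $\ell$. Finally, Lemma~\ref{lem:levi} gives
\[
\sum_\rho\varepsilon_\rho\,\rho\otimes\mathrm{Res}^C_{C_L}\psi_\rho=\sum_\mu\varepsilon_\mu R_L^G(\mu)\otimes\psi_\mu,
\]
where $\mu$ runs over the constituents of $R_T^L(1)$. By Frobenius reciprocity, this is the compatibility with induction. \qed

\section{Affine Springer Fibers and Stokes Data}\label{sec:asf}

\subsection{}

We return to the complex group $G$ of the introduction, so that $\phi=1$ and $w$ is elliptic. We recall the setting of~\cite{OY}.

The slope $\nu$ determines a $\mathbf{G}_m$-action on the loop group, with reductive fixed subgroup $G_0$, and a finite-dimensional eigenspace $V$ in the loop Lie algebra. For regular semisimple $\gamma\in V$, the characteristic polynomial of $\gamma(z)$ is that of $z^\nu a$ for a point $a\in\cc^\reg/C$. The resulting map $V^{\mathrm{rs}}\to\cc^\reg/C$ has a Kostant section. The stabilizer $S_\gamma\subseteq G_0$ is isomorphic to the finite group of $w$-fixed points on a maximal torus. It is also the component group of the centralizer of $\gamma$ in the loop group.

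Let $\Fl_\gamma$ be the affine Springer fiber. The spaces $\HH^*(\Fl_\gamma)^{S_\gamma}$ depend only on $a$. They form a local system on $\cc^\reg/C$, with a Springer action of $W$ that is trivial in degree $0$. By definition,
\[
\mathcal{E}_\nu=\mathrm{gr}^P\,\HH_{\mathbf{G}_m}^*(\Fl_\gamma)^{S_\gamma}|_{\epsilon=1},
\]
where $P$ is the perverse filtration and $\epsilon$ is the equivariant parameter.

Let $E(y,b)$ be the trace of $(y,b)\in W\times\Br_C$ on $[\mathcal{E}_\nu]$. Alternating traces are unaffected by the filtration and, by the Gysin sequence, by the passage to equivariant cohomology. So $E(y,b)$ is also the trace on $\HH^*(\Fl_\gamma)^{S_\gamma}$.

\begin{lem}\label{lem:mono}
The $\Br_C$-module $\mathcal{E}_\nu$ is semisimple, and its even and odd parts have no common constituent. Moreover, $E(y,b)=E(y,b^{-1})=E(y^{-1},b)$.
\end{lem}

\begin{proof}
By localization, $\HH_{\mathbf{G}_m}^*(\Fl_\gamma)|_{\epsilon=1}$ is the cohomology of the $\mathbf{G}_m$-fixed locus, compatibly with parity. This locus is a disjoint union of fibers of maps $f_i:G_0\times^{B_i}V_i\to V$, where $B_i\subseteq G_0$ is a Borel subgroup and $V_i\subseteq V$ is a $B_i$-stable subspace. The $f_i$ are projective, and smooth over $V^{\mathrm{rs}}$~\cite[\S5]{OY}. By Deligne~\cite[\S1]{D87}, the monodromy is semisimple, and each simple constituent has a nondegenerate invariant Hermitian form. So $E(y,b^{-1})=\overline{E(y,b)}$. The symmetries follow, since $E$ takes rational values and $y^{-1}$ is conjugate to $y$.

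Suppose that a simple local system occurs in $R^kf_{i*}\CC$ and $R^{k'}f_{j*}\CC$. By the decomposition theorem, there is a nonzero map $Rf_{i*}\CC\to Rf_{j*}\CC[k'-k]$. Up to an even shift, such maps are Borel--Moore classes on the fiber product of $f_i$ and $f_j$. This fiber product is stratified by vector bundles over the $G_0$-orbits in $G_0/B_i\times G_0/B_j$, so it has no odd homology. Hence $k'-k$ is even.
\end{proof}

In particular, it does not matter whether we regard the monodromy as a left or a right action.

\subsection{}

Let $\mathcal{U}\subseteq G$ be the unipotent variety, with Springer resolution $\tilde{\mathcal{U}}$. Put
\[
Z^\circ=\{(\xi,g)\mid g\in\mathcal{U},\ D_\beta\xi=g\xi\},\qquad Z=Z^\circ\times_{\mathcal{U}}\tilde{\mathcal{U}}.
\]
Restriction to $[1,\beta]$ makes these into $G$-varieties, defined over $\ZZ$. The maps $D_b$ for $b\in\Br_C$ are automorphisms of them over $\mathcal{U}$. The cohomology of $Z$ is that of $Z^\circ$ with coefficients in the Springer sheaf, so it has a commuting action of $W$.

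\begin{prop}\label{prop:betti}
There is a $W$-equivariant isomorphism $\HH^*(\Fl_\gamma)^{S_\gamma}\simeq\HH_G^*(Z)$ that carries the monodromy to the action of the maps $D_b$. The variety $Z$ is smooth, and $G$ acts on it with finite stabilizers.
\end{prop}

\begin{proof}
\emph{Step 1.}
We use the algebraic space $\mathcal{M}\to\mathbf{A}^1$ of~\cite[\S\S2--3]{BBMY}. Its fiber $\mathcal{M}_\lambda$ classifies $G$-bundles on $\mathbf{P}^1$ with a $\lambda$-connection that is regular on $\mathbf{G}_m$, together with the following data. At $0$, the pole is simple, with nilpotent residue, and a Borel containing the residue is given. At $\infty$, there is a $K$-level structure in which the connection lies in
\[
\lambda\,d+(\gamma+\mathfrak{g}_{\le0})\,dz/z.
\]
Here $\mathfrak{g}(\!(z^{-1})\!)$ is graded so that $\gamma$ has degree $\nu$, and $K$ is the pro-unipotent group with Lie algebra $\mathfrak{g}_{\le-\nu}+\mathfrak{z}_{<0}$, where $\mathfrak{z}$ is the centralizer of $\gamma$.

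It is proved there that $\mathcal{M}$ is smooth over $\mathbf{A}^1$ of relative dimension $\nu|\Phi|-r$, that there is a natural map $\Fl_\gamma\to\mathcal{M}_0$, and that the restrictions
\[
\HH^*(\Fl_\gamma)\leftarrow\HH^*(\mathcal{M})\to\HH^*(\mathcal{M}_1)
\]
are isomorphisms. They commute with $S_\gamma$, which acts on level structures. They commute with $W$, since all three spaces are pulled back from the Springer resolution along compatible residue maps. In the elliptic case the spaces are of finite type, and they vary algebraically with $\gamma$. By generic base change, the restrictions are maps of local systems over a dense open subset of $\cc^\reg/C$, whose fundamental group surjects onto $\Br_C$. So we may replace $\Fl_\gamma$ by $\mathcal{M}_1$.

\emph{Step 2.}
The group $K$ acts simply transitively on $d+(\gamma+\mathfrak{g}_{\le0})\,dz/z$ by gauge transformations. This is checked one degree at a time. The operator $\mathrm{ad}\,\gamma$ is invertible on $\mathfrak{z}^\perp$. The operator $z\partial_z$, followed by projection to $\mathfrak{z}$, acts on $\mathfrak{z}_j$ by the scalar $j$. Finally, $\mathfrak{z}_0=0$ by ellipticity.

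So a level structure amounts to a formal isomorphism with $d+\gamma\,dz/z$. The formal automorphism group of this connection consists of the $w$-fixed points of a torus, and is identified with $S_\gamma$. Every connection of the same irregular class is formally isomorphic to it, because $1-w$ is surjective on the torus. Let $\mathcal{P}\to\mathcal{M}_1$ be the $G$-torsor of frames at $z=1$. Then $S_\gamma$ acts freely on $\mathcal{P}$. The manifold $\mathcal{P}/S_\gamma$ classifies framed connections with this irregular class at $\infty$ and the above data at $0$.

\emph{Step 3.}
Fix a point $\tilde a$ in the universal cover of $\cc^\reg$ lying over $a$, and map it to $\mathcal{Y}$. Let $\theta$ be a direction such that $R_{\nu\theta}\tilde a$ lies in a chamber. The flat automorphisms of moderate growth near the ray $\arg z=\theta$ form a Borel subgroup $B_\theta\subseteq G$. We have $B_{\theta+2\pi}=gB_\theta$, where $g$ is the monodromy. When the flow line passes from $u\mathcal{Y}_1$ to $u\mathbf{w}_J\mathcal{Y}_1$, the two Borels are in position $w_J$.

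By the irregular Riemann--Hilbert correspondence, these data classify the germs of connections with the given irregular class, and each $B_\theta$ depends holomorphically on parameters; see~\cite{Si,Bo,BY} and~\cite[\S4]{BBMY}. At $0$, extensions with nilpotent residue correspond to unipotent monodromy, and the exponential map matches the Springer fibers.

Define a gallery $\xi_{\tilde a}$ by $\xi_{\tilde a}(u)=B_\theta$ whenever $R_{\nu\theta}\tilde a\in u\mathcal{Y}_1$. We obtain a $G$-equivariant holomorphic bijection
\[
\mathrm{RH}_{\tilde a}:\mathcal{P}/S_\gamma\to Z,
\]
compatible with the Springer actions. The stabilizer in $G$ of a point of $Z^\circ$ is the automorphism group of a connection. It embeds in $S_\gamma$, so it is finite.

\emph{Step 4.}
We show that $Z$ is smooth. Let $Z'$ be the variety of sequences $(B_0,\dots,B_k,g)$ of type $\beta$ with $B_k=gB_0$, where now $g\in G$ is arbitrary. It is smooth of dimension $\dim G+l(\beta)$. For $h\in B_i$, we can replace a point by $(B_0,\dots,B_i,hB_{i+1},\dots,hB_k,hg)$. So the image of the differential of $Z'\to G$ contains each $\mathrm{Lie}(B_i)$, as well as the image of $1-\mathrm{Ad}(g)$. A vector orthogonal to all of these lies in the Lie algebra of the stabilizer. If $g$ is unipotent, that vector is zero.

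Hence $Z'\to G$ is smooth along $Z^\circ$, and $Z$ is smooth of dimension $\dim G+\nu|\Phi|-r$. So $\mathrm{RH}_{\tilde a}$ is a holomorphic bijection between manifolds of the same dimension, and is therefore an isomorphism. It gives $\HH^*(\mathcal{M}_1)^{S_\gamma}\simeq\HH_G^*(Z)$.

\emph{Step 5.}
Near a given $\tilde a$, the gallery $\xi_{\tilde a}$ is a regular function of $g$ and of the $B_\theta$ in finitely many fixed directions. So $\mathrm{RH}_{\tilde a}$ is continuous in $\tilde a$, and it trivializes our local system over the universal cover. By construction, $\xi_{b\tilde a}(bu)=\xi_{\tilde a}(u)$. That is, $\mathrm{RH}_{\tilde a}=D_b\circ\mathrm{RH}_{b\tilde a}$, which identifies the monodromy.
\end{proof}

\section{\texorpdfstring{Specialization at $q=1$}{Specialization at q=1}}\label{sec:proof}

\subsection{}\label{ss:choice}

Choose a large prime $p$. Then the reduction of $Z$ modulo $p$ is smooth with finite stabilizers, and its equivariant cohomology is the same $W\times\Br_C$-module as over $\CC$. From now on, $G$ and $Z$ are over $\bar\FF_p$, and $F$ is the split Frobenius map for $q=p^2$. By Proposition~\ref{prop:betti}, Poincar\'e duality, and Lemma~\ref{lem:mono},
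\begin{equation}\label{eq:E}
E(y,b)=\tr\bigl(yD_b^*\mid\HH_c^*([Z/G])\bigr).
\end{equation}

For large $n$, Theorem~\ref{thm:dl} applies to $X_n=X(\beta,F^n)$. The Iwahori--Hecke algebra of $G^{F^n}$, with standard basis $T_y$, acts on the space $\CC[\mathcal{B}^{F^n}]$. Writing $\chi_{q^n}$ for its simple modules, we have
\begin{equation}\label{eq:inv}
\bigl(\HH_c^*(X_n)\otimes\CC[\mathcal{B}^{F^n}]\bigr)^{G^{F^n}}=\bigoplus_\chi M_{\rho_\chi}\otimes\chi_{q^n}.
\end{equation}
The operator $F^*$ acts on \eqref{eq:inv} and commutes with all $D_b^*$ and $T_y$. By Schur's lemma, it acts on each nonzero summand by a scalar $\omega_\chi\ne0$.

The traces of the operators $F^*T_y$ on \eqref{eq:inv} are averages of point counts, so they are rational. The Iwahori--Hecke algebra is split over $\QQ$ because $q$ is a square, so $\omega_\chi\in\QQ$. Moreover, $\omega_\chi$ is a Frobenius eigenvalue on an $\FF_q$-variety of dimension $l(\beta)$. So it is an integer of absolute value at most $q^{l(\beta)}$.

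There are thus finitely many possibilities for the $\omega_\chi$ and for the labelling of Theorem~\ref{thm:dl}. Fix an infinite set $\mathcal{N}$ of factorials such that these data are the same for all $n\in\mathcal{N}$. This labelling is the one in Theorem~\ref{main}.

\subsection{}

\begin{thm}\label{thm:trace}
For all $y\in W$ and $b\in\Br_C$,
\[
\det(1-y\mid\hh)\,E(y,b)=\sum_\chi\varepsilon_\chi\,\chi(y)\,\psi_\chi(b)|_{x=1}.
\]
\end{thm}

\begin{proof}
By Lemma~\ref{lem:mono}, we may prove this with $\psi_\chi(b^{-1})$ on the right. Call a function of $n$ an \dfemph{exponential sum} if it has the form $\sum_ic_i\mu_i^n$, with finitely many $\mu_i\in\CC^\times$. If such a function vanishes at all large multiples of some positive integer, then it vanishes at $0$. When $b$ is replaced by $b\ft^j$, both sides of the identity become exponential sums in $j$. So we may assume that $b$ is positive and cofinal.

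\emph{Step 1. The second period.}
For $k\ge1$, put
\[
Y_k=\{\xi\mid F^kD_b\xi=\xi\}.
\]
The automorphism $\mathbf{s}\mapsto\mathbf{s}^{-1}$ of $\Br_W$ preserves the set of galleries. It identifies $Y_k$ with $X(b^{\mathrm{rev}},F^k)$, and $D_\beta^{-1}$ with $D_{\beta^{\mathrm{rev}}}$, where $\mathrm{rev}$ denotes reversal of words. Fix a large $k$. By Proposition~\ref{prop:lef}, for all $g\in G^{F^k}$ and \emph{all} $n\ge0$,
\begin{equation}\label{eq:Y}
\tr\bigl((gF^nD_\beta^{-1})^*\mid\HH_c^*(Y_k)\bigr)=|\{\xi\mid D_\beta\xi=gF^n\xi,\ F^kD_b\xi=\xi\}|.
\end{equation}
Denote this number by $\varphi_n(g)$. Let $X_y$ be the variety of Borels $B$ such that $B$ and $F^kB$ are in position $y$. Define
\[
N(n)=\frac{1}{|G^{F^k}|}\sum_{g\in G^{F^k}}\varphi_n(g)\,\tr\bigl((gF^n)^*\mid\HH_c^*(X_y)\bigr).
\]
This is the trace of $(F^*)^n(D_\beta^{-1})^*$ on $(\HH_c^*(Y_k)\otimes\HH_c^*(X_y))^{G^{F^k}}$. The two operators commute and $F^*$ is invertible. So $N$ is an exponential sum on $n\ge0$.

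\emph{Step 2. The value at $n=0$.}
Let $T'$ be a maximal torus of type $y$ for $F^k$, with Green function $Q_y$. The second factor in $N(0)$ is $R_{T'}^G(1)(g)$. Since $\varphi_0$ is a combination of unipotent characters, it is orthogonal to $R_{T'}^G(\theta)$ for $\theta\ne1$. So we may replace $R_{T'}^G(1)$ by $\sum_\theta R_{T'}^G(\theta)$. This sum equals $\det(q^k-y)\,Q_y$ on unipotent elements, and vanishes elsewhere. By \eqref{eq:Y},
\[
N(0)=\frac{\det(q^k-y)}{|G^{F^k}|}\sum_{(\xi,g)}Q_y(g),
\]
where $(\xi,g)$ runs over the fixed points of $F^kD_b$ on $Z^\circ$.

By Kazhdan~\cite{Ka}, $Q_y(g)$ is the trace of $yF^k$ on the stalk of the Springer sheaf at $g$. For large $k$, Fujiwara's theorem (see~\cite{Va}) therefore identifies the sum with the trace of $y(F^kD_b)^*$ on $\HH_c^*(Z)$. As $G$ is connected and commutes with $D_b$, the Leray spectral sequence for $Z\to[Z/G]$ gives
\begin{equation}\label{eq:zero}
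N(0)=\det(q^k-y)\,\tr\bigl(y(F^kD_b)^*\mid\HH_c^*([Z/G])\bigr).
\end{equation}

\emph{Step 3. The values at large $n$.}
Let $n\ge1$. Consider the groupoid of commuting pairs $(F_1,F_2)=(gF^n,hF^k)$ in $G\rtimes\langle F\rangle$, modulo conjugation by $G$. Give such a pair the weight
\[
|\{\xi\mid D_\beta\xi=F_1\xi,\ F_2D_b\xi=\xi\}|\cdot|\{B\in\mathcal{B}^{F_1}\mid B,\,F_2B\text{ are in position }y\}|.
\]
By Lang's theorem, we can normalize $h=1$. The groupoid becomes $G^{F^k}$ modulo twisted conjugation, and \eqref{eq:Y} shows that its weighted count is $N(n)$.

We can instead normalize $g=1$. The weighted count is then an average over $h\in G^{F^n}$. For large $n$, Proposition~\ref{prop:lef} identifies the first factor of the weight with the trace of $(hF^kD_b)^*$ on $\HH_c^*(X_n)$. The second factor is the trace of $(hF^k)^*T_{y^{-1}}$ on $\CC[\mathcal{B}^{F^n}]$. So $N(n)$ is the trace of $(F^*)^kD_b^*T_{y^{-1}}$ on \eqref{eq:inv}. For large $n\in\mathcal{N}$, this means that
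\begin{equation}\label{eq:large}
N(n)=\sum_\chi\varepsilon_\chi\,\omega_\chi^k\,\chi_{q^n}(T_{y^{-1}})\,q^{nl(b)}\,\psi_\chi(b^{-1})|_{x=q^n}.
\end{equation}

\emph{Step 4. Interpolation.}
The right side of \eqref{eq:large} is a fixed Laurent polynomial in a root of $q^n$, so it is an exponential sum in $n$. By the Skolem--Mahler--Lech theorem, the set where two exponential sums agree is the union of a finite set and finitely many arithmetic progressions. Here, one of these progressions contains infinitely many factorials. So it contains all large multiples of its modulus, and \eqref{eq:large} holds at $n=0$. Comparing with \eqref{eq:zero}, we find that
\[
\det(q^k-y)\,\tr\bigl(y(F^kD_b)^*\mid\HH_c^*([Z/G])\bigr)=\sum_\chi\varepsilon_\chi\,\omega_\chi^k\,\chi(y)\,\psi_\chi(b^{-1})|_{x=1}
\]
for all large $k$. Both sides are exponential sums in $k$. Set $k=0$ and use \eqref{eq:E}.
\end{proof}

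\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}

Standard modules are free over the polynomial subalgebra $\CC[\hh]$. So the map
\[
M\mapsto\sum_i(-1)^i\,\mathrm{Tor}_i^{\CC[\hh]}(\CC,M)
\]
is an isomorphism $\mathsf{K}_0(\mathsf{O}_\nu)\to\mathsf{K}_0(W)$ that sends $\Delta_\nu(\chi)$ to $\chi$. By the Koszul complex, it sends a finite-dimensional module $M$ to the virtual character $y\mapsto\det(1-y)\tr(y\mid M)$. The characters of the finite-dimensional simple $\Br_C$-modules are linearly independent. Hence Theorem~\ref{thm:trace} gives the formula of Theorem~\ref{main}(2), with the second factors viewed as virtual $\Br_C$-modules.

By Lemma~\ref{lem:mono}, $\mathcal{E}_\nu=\bigoplus_DL_D\otimes D$, where $D$ runs over simple $\Br_C$-modules and each $L_D$ is purely even or purely odd. So if $L_D\ne0$, then $D$ has a nonzero coefficient in $[\mathcal{E}_\nu]$. It must then be a composition factor of some $\psi_\chi|_{x=1}$, and hence an $H(1)$-module. This completes the proof of Theorem~\ref{main}.

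Taking the coefficient of $D$ gives Corollary~\ref{cor}(1). The invariants of $\Br_C$ form $L_\nu(1)$ by~\cite[Thm.\ 8.2.3]{OY}, and they are even because they contain the unit class. This gives (2). Part (3) follows by taking dimensions in the second factor and using \eqref{eq:deg}, since $\Deg_\rho(\zeta)=0$ for $\rho\notin\Uch_T$~\cite{BMM}. \qed

\subsection{Dependence on the Slope}\label{ss:e8}

Let $G$ be of type $E_8$, and let $m=15$. Then $C$ is cyclic of order $30$. The parameters of $H(x)$ are obtained from those for $m=30$, listed in~\cite[\S8]{TX}, by the substitution $x\mapsto-x$. Those that specialize to $1$ are the $x^c$ with
\[
2c\in\{0,4,6,7,8,9,10,12,16\}.
\]
The corresponding Schur elements vanish to order $8$ at $x=1$, so these parameters belong to principal series characters $\rho_\chi$.

Let $a_\chi$ and $A_\chi$ be the valuation and degree of $\Deg_{\rho_\chi}$. The degree formula gives $a_\chi+A_\chi=30c$. So the lowest weight of $\Delta_\nu(\chi)$ exceeds that of $\Delta_\nu(1)$ by $\nu(a_\chi+A_\chi)=2cd$. By Corollary~\ref{cor}(2), exactly nine standard modules occur in $[L_\nu(1)]$, one for each value of $c$.

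The element $-1\in W$ acts on the degree-$j$ part of $L_\nu(1)$ by $(-1)^j$. So it acts by $(-1)^d$ on the character $\chi$ with $2c=7$, which is one of the characters of degree $4096$. The nine characters for $\nu=\frac1{15}$ therefore differ from those for $\nu=\frac2{15}$. No single labelling satisfies Theorem~\ref{main}(2) at both slopes.

\end{document}
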